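\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\pp}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathcal F}
\newcommand{\Sec}{\mathcal S}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[A nonradial Matano--Merle theorem]{A nonradial Matano--Merle theorem for the supercritical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of $u_t=\Delta u+u^p$ with zero boundary values in a smooth bounded domain of $\R^n$, $n\ge3$, for $p$ strictly between the Sobolev and Joseph--Lundgren exponents. In this range type II blow-up is impossible for radial solutions, and nonradial examples of it are known. We prove that every blow-up is of type I when the domain and the initial datum are even and nonincreasing in each $|x_i|$. The result covers the whole range of exponents and all such data, with no closeness to radial symmetry. Intersection counting is unavailable here. We replace it by two incompatible inequalities for the rotation of the tail of a concentrating core. One comes from Pohozaev's identity and the other from continuing the flow to complex times.
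\end{abstract}

\maketitle

\section{Introduction}

The problem
\be\label{P}
u_t=\Delta u+u^p\ \text{ in }\Omega\times(0,T),\qquad u=0\ \text{ on }\pp\Omega\times(0,T),\qquad u(\cdot,0)=u_0\ge0
\ee
is the basic testing ground for singularity formation in parabolic equations. Here $p>1$, $\Omega\subset\R^n$ is smooth and bounded, $n\ge3$, and $u_0\in L^\infty(\Omega)$. If the maximal existence time $T$ is finite, the blow-up is called of type I when
$$\limsup_{t\to T}\,(T-t)^{\frac1{p-1}}\|u(\cdot,t)\|_\infty<\infty,$$
and of type II otherwise. Which alternative occurs depends on the position of $p$ relative to
$$p_S=\frac{n+2}{n-2},\qquad p_{JL}=\begin{cases}\infty,& n\le10,\\ 1+\frac4{n-4-2\sqrt{n-1}},& n\ge 11.\end{cases}$$

For $p<p_S$ only type I occurs \cite{gk,q1}. For $p=p_S$ and $n\ge7$, type II has been excluded without symmetry assumptions \cite{ww,mtz}. For $p>p_{JL}$ type II solutions exist \cite{hv,collot,cmr}.

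In the remaining range $p_S<p<p_{JL}$, Matano and Merle \cite{mm1,mm2} proved that radial solutions in a ball blow up with type I; see also \cite{miz}. Their proof counts intersections of functions of one variable, and the conclusion can fail without radial symmetry. Del Pino, Musso and Wei \cite{dmw} constructed type II blow-up along a boundary circle of a nonconvex domain, for $p=\frac{n+1}{n-3}$ and $n\ge7$. With Zhou \cite{dmwz} they constructed type II blow-up along a collapsing sphere for $p=3$, $n\ge5$.

The authors of \cite{dmw} suggested that type II blow-up in this range is caused by geometry, and that the Matano--Merle theorem might persist in convex domains. As far as we know, the available type I results for nonradial supercritical solutions require either monotonicity in time \cite{fm} or closeness to a type I regime \cite{crs,www}. In this paper we prove the Matano--Merle theorem for an entire class of nonradial solutions.

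Call a function $f$ on $\R^n$ \emph{bell-shaped} if
$$f(x)\le f(x')\qquad\text{whenever }|x_i'|\le|x_i|\ \text{ for } i=1,\dots,n.$$
Call a domain bell-shaped if its indicator function is. Every convex domain that is symmetric about the coordinate hyperplanes is bell-shaped, for instance every ellipsoid. Functions on $\Omega$ are extended by zero.

\begin{theorem}\label{teo1}
Let $n\ge3$ and $p_S<p<p_{JL}$. Let $\Omega$ be a smooth bounded bell-shaped domain and let $u_0\in L^\infty(\Omega)$ be nonnegative and bell-shaped. If the solution of \eqref{P} blows up in finite time, then the blow-up is of type I.
\end{theorem}

For $3\le n\le10$ this covers every supercritical exponent. There is no restriction on the size or anisotropy of the data, and no exceptional set of data. In particular the theorem applies to solutions on the threshold between decay and blow-up. We also show, for every $p>p_S$, that all blow-up profiles of such solutions are radial (Theorem \ref{teo2}). Monotonicity cannot simply be dropped, since the solutions of \cite{dmw} are even in every coordinate.

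We do not settle the case of arbitrary data in a convex domain. We also do not treat $\Omega=\R^n$, where $u^p$ need not depend holomorphically on $u$ near spatial infinity.

Section \ref{s:profile} uses the auxiliary function method of Friedman and McLeod \cite{fm}, the Giga--Kohn energy \cite{gk}, and $\ve$-regularity in the manner of \cite{cdz}. The uniqueness of the radial singular profile is known \cite{q2}; we include the short argument. Lemma \ref{l:exp} rests on an inequality of the kind used by Simon \cite{simon}. The splitting into coupled inner and outer unknowns is modeled on \cite{dmw}. Energy and Pohozaev-type identities have been used to exclude concentration for $p=p_S$ in \cite{ww,mtz}. We believe that the argument of Sections \ref{s:outer}--\ref{s:inner} is new.

\medskip
{\bf Notation.} We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on the solution, and $A\asymp B$ for two-sided bounds. We put $r=|x|$ and $\tau=\log r$. The mean of $f$ over spheres is $\av f$, and $f^\perp=f-\av f$. A bar denotes complex conjugation.

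\section{Scheme of the proof}\label{s:scheme}

We shift time so that $u$ is defined for $-T<t<0$ and blows up at $t=0$. Set
$$m=\frac2{p-1},\qquad \gamma=\frac{n-2}2,\qquad\beta=\gamma-m>0,\qquad L^{p-1}=m(n-2-m).$$
Then $U=L|x|^{-m}$ is the singular steady state. The rescaled solution is
$$w(y,s)=|t|^{m/2}u(|t|^{1/2}y,t),\qquad s=-\log|t|,$$
and the stationary equation in these variables is
\be\label{ss}
\Delta w-\tfrac12y\cdot\nabla w-\tfrac m2w+w^p=0.
\ee

\begin{theorem}\label{teo2}
Let $p>p_S$, and let $\Omega,u_0$ be as in Theorem \ref{teo1}. The origin is the only blow-up point. Every sequence $s_j\to\infty$ has a subsequence along which one of the following holds:
\begin{itemize}
\item[(a)] $w(\cdot,s_j)$ converges in $C^2_{loc}(\R^n)$ to a bounded radial solution of \eqref{ss};
\item[(b)] $w(\cdot,s_j)\to U$ in $C^2_{loc}(\R^n\setminus\{0\})$.
\end{itemize}
If $p<p_{JL}$ and the blow-up is of type II, then {\rm(b)} holds along every sequence.
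\end{theorem}

Given this result, Theorem \ref{teo1} amounts to showing that $w\to U$ is impossible. Write $u=r^{-m}(L+v)$. Then
\be\label{ef}
r^2v_t=v_{\tau\tau}+2\beta v_\tau+\Delta_Sv+g(v),\qquad g(v)=(L+v)^p-L^{p-1}(L+v),
\ee
where $\Delta_S$ is the Laplacian of the unit sphere. The primitive $G(v)=\int_0^vg$ is positive for $v\ge-L$, $v\ne0$. The condition $p<p_{JL}$ means exactly that
$$g'(0)=2(n-2-m)=\beta^2+\omega^2\qquad\text{with }\omega>0.$$
The function $\varphi=r^\beta v=r^\gamma(u-U)$ solves
\be\label{phi}
\varphi_t=A\varphi+N(\varphi),\qquad A=\pp_r^2+\frac1r\pp_r+\frac{\omega^2+\Delta_S}{r^2},\qquad N(\varphi)=r^{\beta-2}\big(g(v)-g'(0)v\big).
\ee
The radial kernel of $A$ consists of the oscillating functions $r^{\pm i\omega}$. We record the amplitude and phase of this oscillation in one complex number,
\be\label{z}
z[\varphi]=r^{i\omega}\big(\omega\av\varphi+i\av\varphi_\tau\big),\qquad\text{which satisfies}\qquad \pp_rz[\varphi]=i\,r^{1+i\omega}A\av\varphi.
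\ee
For radial $\varphi=r^\beta a$ we have
\be\label{zid}
\tfrac12|z[\varphi]|^2=r^{2\beta}\big(\tfrac12a_\tau^2+\tfrac12g'(0)a^2+\beta aa_\tau\big).
\ee

We now describe the argument informally.

\medskip
{\it The inner problem.} A smooth core of size $\lambda(t)$ leaves a tail with $z\approx\text{const}\cdot\lambda^{\beta+i\omega}$. As the core shrinks, $z$ spirals to zero clockwise. The energy and Pohozaev identities give the exact form of this statement,
\be\label{innerineq}
\im(\bar z\dot z)\le\frac{\omega}{2\beta}\frac d{dt}|z|^2 .
\ee
No classification of the core is needed.

\medskip
{\it The outer problem.} For the linear radial equation outside the core, the tail can on average only rotate in the opposite direction. The difficulty is that the nonradial part of $u$ forces the radial mode, and this forcing may be far larger than $z$. Indeed $z$ may vanish to infinite order at $t=0$. We therefore use the analyticity of the forcing rather than its size. For each $t_1$ we switch off the core at time $t_1$ and continue the resulting singular solution to a wide sector of complex times. Integration along loops around the blow-up time removes the forcing and leaves a linear relation between $z$ and $\bar z$. That relation contradicts \eqref{innerineq}.

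\medskip
Section \ref{s:profile} proves Theorem \ref{teo2}. Section \ref{s:core} shows that the core is smaller than $|t|^{1/2}$ by a power. Sections \ref{s:outer} and \ref{s:relation} treat the outer problem. Section \ref{s:inner} treats the inner problem and concludes.

\section{Finding the blow-up profile}\label{s:profile}

By uniqueness, and by comparison with reflections across the planes $x_i=\text{const}$, the solution stays bell-shaped. In particular $\|u(\cdot,t)\|_\infty=u(0,t)$. Let $\LL=\pp_t-\Delta-pu^{p-1}$ and fix $R$ with $\overline{B_{2R}}\subset\Omega$. All estimates below are for $t$ close to $0$.

\begin{lemma}\label{l:mono}
{\rm(i)} $u$ is bounded outside every neighborhood of the origin.

{\rm(ii)} For a large constant $K$ put
$$\vartheta=K\tanh(Kx_2),\qquad\psi=-\vartheta\,\pp_1u,\qquad X=\psi+\pp_{12}u,\qquad J=x_1\pp_2u-x_2\pp_1u .$$
In $Q=B_R\cap\{x_1>0,x_2>0\}$ we have $X\ge0$, $|J|\lesssim\psi$, and
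\be\label{sys}
\LL\psi=2\vartheta'X,\qquad \LL X=2\vartheta'X+p(p-1)u^{p-2}\pp_1u\,\pp_2u,\qquad\LL J=0 .
\ee
The same holds for every ordered pair of coordinates.

{\rm(iii)} $u\lesssim d^{-m}$ and $|\nabla u|\lesssim d^{-m-1}$, where $d=\min\{|x|,|t|^{1/2}\}$.
\end{lemma}

\begin{proof}
(i) The function $P=-\pp_1u$ satisfies $\LL P=0$. It is therefore a nonnegative, nontrivial supersolution of the heat equation in $\Omega^+=\Omega\cap\{x_1>0\}$. By Hopf's lemma, $P\ge cx_1$ on bounded parts of $\Omega^+$ away from $\pp\Omega$, uniformly for $t\ge-T/2$.

Take $1<q<p$, $0\le\chi\in C_c^\infty(\Omega^+)$ and a large integer $k$. By Young's inequality,
$$\LL(\chi^ku^q)\le\chi^{k-2}u^q\big(C-(p-q)\chi^2u^{p-1}\big).$$
On the set where the bracket is nonnegative, $\chi^ku^q$ is bounded. On its complement we apply the maximum principle. We obtain $P\ge c\chi^ku^q$. Integrating along the $x_1$ axis shows that $u(ae_1,t)$ is bounded for each $a>0$. The same holds on the other axes, and (i) follows by monotonicity.

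(ii) The identities \eqref{sys} follow by differentiation, using $\vartheta''=-2\vartheta\vartheta'$. By (i) and evenness, $|\pp_{12}u|+|J|\lesssim x_1x_2$ on the parabolic boundary of $Q\times(-T/2,0)$. Since $P\ge cx_1$, we have $X\ge0$ and $|J|\lesssim\psi$ there if $K$ is large. As $\pp_1u\,\pp_2u\ge0$, the maximum principle first gives $X\ge0$ inside, and then $|J|\lesssim\psi$.

(iii) By (ii), the quantities $-\pp_iu/x_i$ are comparable to each other in $B_R$. Up to a factor $2$ they are minus the derivatives of $u$ in the variables $x_i^2$. Integrating along a segment in those variables gives $u(x,t)\le u(x',t)$ whenever $C|x'|\le|x|\le R$.

A solution that exceeds a large multiple of $r^{-m}$ on $B_r$ blows up within time $r^2$, by the first eigenfunction method. Hence $\min_{B_r}u(\cdot,t)\lesssim r^{-m}$ for $r^2\le|t|$, and so $u\lesssim|x|^{-m}$ for $|x|^2\le|t|$. Monotonicity along rays and parabolic estimates give (iii).
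\end{proof}

Let $\|\cdot\|$ denote the norm of $L^2(e^{-|y|^2/4}dy)$, and let
$$E(w)=\int\Big(\tfrac12|\nabla w|^2+\tfrac m4w^2-\tfrac1{p+1}w^{p+1}\Big)e^{-|y|^2/4}dy .$$
The Giga--Kohn identity \cite{gk} reads
\be\label{gk}
\frac d{ds}E(w)=-\|w_s\|^2+O(e^{-s}).
\ee
It holds uniformly for similarity variables centered at any $(a,t')$ with $|a|\le R$, $t'\le0$. The error is the boundary term, which is exponentially small in $e^s$ because $\nabla u$ is bounded on $\pp\Omega$.

\begin{lemma}\label{l:eps}
There is $\ve_1>0$ with the following property. Let $r\le\ve_1$, $|a|\le R/2$ and $-\ve_1\le t'\le0$. Suppose that
$$u+r|\nabla u|\le\ve_1r^{-m}\quad\text{at time }t'-4r^2\text{ on }\{|x|\ge\ve_1r,\ |x-a|\le r/\ve_1\}.$$
Then $u\lesssim r^{-m}$ in $B_{r/2}(a)\times(t'-r^2/4,t')$.
\end{lemma}

\begin{proof}
Suppose this fails along a sequence with $\ve_1\to0$ and $r^m\sup u\to\infty$. Use Lemma \ref{l:mono}(iii) and $2m+2<n$. For all centers in $B_r(a)\times(t'-r^2,t')$, the energy at time $t'-4r^2$ is at most $o(1)$. These centers are regular points, so the energy tends to $0$ as $s\to\infty$. By \eqref{gk}, the total dissipation $\int\|w_s\|^2ds$ about each of them is $o(1)$.

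By the doubling lemma \cite{pqs}, rescalings about some of these centers converge to a bounded solution in $B_1\times(-1,0]$ which equals $1$ at $(0,0)$. Its dissipation vanishes, so it is self-similar about $(0,0)$. A bounded self-similar solution vanishes on $x=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo2}]
By Lemma \ref{l:mono}(iii), $E(w)$ is bounded. By \eqref{gk}, along a subsequence $w(\cdot,s_j+s)$ converges away from the origin to a solution $w_\infty(y)$ of \eqref{ss}, with $0\le w_\infty\lesssim1+|y|^{-m}$.

\emph{The limit is radial.} Let $J=y_1\pp_2w_\infty-y_2\pp_1w_\infty$ and $\psi=-y_2\pp_1w_\infty$. The term $\psi$ in $X$ is of lower order under rescaling. Hence Lemma \ref{l:mono}(ii) gives, in the quadrant $y_1,y_2>0$,
$$\pp_{12}w_\infty\ge0,\qquad|J|\lesssim\psi,\qquad |J|\lesssim y_1|\pp_2w_\infty| .$$
We may assume $\psi>0$, since otherwise $\psi\equiv0$ and $J\equiv0$. The operator $-\Delta+\frac12y\cdot\nabla+\frac m2-pw_\infty^{p-1}$ maps $J$ to $0$ and $\psi$ to $2\pp_{12}w_\infty$. So the bounded function $\Theta=J/\psi$ satisfies
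$$\operatorname{div}\big(\psi^2e^{-|y|^2/4}\nabla\Theta\big)=2e^{-|y|^2/4}\psi\,\pp_{12}w_\infty\,\Theta .$$
Multiply by $\Theta$ and integrate. Cut-offs contribute nothing in the limit, because $\psi$ vanishes on the walls, grows at most linearly, and is $O(|y|^{-m})$ at the origin, with $2m+2<n$. Thus $\Theta$ is constant and $\Theta\,\pp_{12}w_\infty=0$.

If $\pp_{12}w_\infty\equiv0$, differentiating \eqref{ss} twice gives $\pp_1w_\infty\pp_2w_\infty\equiv0$, and so $\pp_2w_\infty\equiv0$. In either case $J\equiv0$. Hence $w_\infty$ is radial.

\emph{The alternative.} The function $a=|y|^mw_\infty-L$ is bounded near the origin, and it solves $a_{\tau\tau}+(2\beta-r^2/2)a_\tau+g(a)=0$. The quantity $\frac12a_\tau^2+G(a)$ is nonincreasing for $r^2<4\beta$. Therefore $a$ tends to $0$ or to $-L$ as $r\to0$, and $a_\tau\to0$.

In the first case this nonnegative quantity vanishes identically, so $w_\infty=U$. In the second case Lemma \ref{l:eps} applies with center $0$ and radius a small multiple of $e^{-s_j/2}$. It gives (a).

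\emph{Type II.} Now let $p<p_{JL}$ and $\limsup w(0,s)=\infty$. Suppose that $\liminf w(0,s)<\infty$. For every large $\alpha$ there are times $s_j\to\infty$ with $w(0,s_j)=\alpha$. They produce a bounded, radially nonincreasing solution $w_\alpha$ of \eqref{ss} with $w_\alpha(0)=\alpha$. By a diagonal argument and the alternative, $w_\alpha\to U$ as $\alpha\to\infty$.

Choose $R_1$ with $p(2U(R_1))^{p-1}<m/2$. For large $\alpha$ and $r\ge R_1$, the difference $f=w_\alpha-U$ solves
$$(r^{n-1}e^{-r^2/4}f')'=c(r)r^{n-1}e^{-r^2/4}f\qquad\text{with }c>0.$$
A zero in $[R_1,\infty)$ would make $f$ unbounded, so there is none. All zeros are simple, so their number is finite and independent of $\alpha$. On the other hand, the linearization of \eqref{ss} at $U$ is oscillatory at $r=0$, since $\omega>0$. By Sturm's theorem the number of zeros tends to infinity with $\alpha$. This contradiction shows that $w(0,s)\to\infty$, which rules out (a).
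\end{proof}

\section{Estimating the size of the core}\label{s:core}

From now on we assume $p_S<p<p_{JL}$ and, for a contradiction, that the blow-up is of type II. Thus $w\to U$.

We first note that $u\lesssim|x|^{-m}$. For $|x|^2\lesssim|t|$ this is Lemma \ref{l:mono}(iii). In the remaining region it follows from Lemma \ref{l:eps} with $a=x$, $t'=0$ and $r$ a small multiple of $|x|$. By parabolic estimates, $v$ and its scale-invariant derivatives of first and second order are bounded in $B_R$.

\begin{prop}\label{p:core}
There are $\delta_0\in(0,1)$ and $c_0\in(0,\frac14)$ such that, for $t$ near $0$ and $r$ small,
\begin{align}
|v^\perp|+r|\nabla v^\perp|&\lesssim r^{\delta_0},\label{perp}\\
|v|+r|\nabla v|&\lesssim r^{\delta_0}\qquad\text{if }r\ge|t|^{1/2+c_0}.\label{power}
\end{align}
\end{prop}

\begin{proof}[Proof of \eqref{perp}]
Let $\lambda(t)=u(0,t)^{-1/m}$ and $d=|x|+\lambda(t)$. For small $r\ge C\lambda(t')$, the hypothesis of Lemma \ref{l:eps} with $a=0$ must fail. By the derivative bounds, $u\gtrsim r^{-m}$ at time $t'-4r^2$ on some ball of radius $cr$ inside $B_{Cr}$. Comparison with the heat equation gives
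$$u(x,t)\gtrsim\big(|x|+|t-t'|^{1/2}+\lambda(t')\big)^{-m}.$$
Taking $x=0$ and exchanging $t$ and $t'$, we find $\lambda(t)\asymp\lambda(t')$ for $|t-t'|\le c\lambda(t')^2$. Hence $u\asymp d^{-m}$ and $|\nabla^ku|\lesssim d^{-m-k}$ for small $d$.

At time $t-d^2$, the function $u$ drops by at least $cd^{-m}$ between $de_1$ and $Cde_1$. So $-\pp_1u\gtrsim d^{-m-1}$ on a ball of radius $cd$ centered on that segment. Comparison with the heat equation in a half ball gives $-\pp_1u\gtrsim x_1d^{-m-2}$ at $(x,t)$, and similarly for $\pp_2u$. The source in the equation \eqref{sys} for $X$ is then at least $cx_1x_2d^{-m-6}$. Comparison in a quarter ball gives $X\gtrsim x_1x_2d^{-m-4}$.

For $\alpha>0$ we have
$$u^\alpha\LL(\psi u^{-\alpha})=2\vartheta'X-\alpha\psi u^{p-1}-\alpha(\alpha+1)\psi\frac{|\nabla u|^2}{u^2}+2\alpha\frac{\nabla\psi\cdot\nabla u}u .$$
By evenness, $\psi/(x_1x_2)$ and $\pp_iu/x_i$ are smooth, with the natural scale-invariant bounds. So the last three terms are $O(\alpha x_1x_2d^{-m-4})$. For small $\alpha$, the function $\psi u^{-\alpha}$ is thus a supersolution near $(0,0)$. The maximum principle gives
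$$|J|\lesssim\psi u^{-\alpha}\lesssim r^2d^{-m-2+\alpha m}\lesssim r^{\alpha m-m}.$$
This bounds the angular derivatives of $v$ by $Cr^{\alpha m}$. Interpolation with the bounds on second derivatives proves \eqref{perp}.
\end{proof}

\begin{lemma}\label{l:exp}
For some $c>0$ we have $\|w(\cdot,s)-U\|\lesssim e^{-cs}$.
\end{lemma}

\begin{proof}
In this proof $r=|y|$ and $\varpi=r^{2\beta}e^{-r^2/4}$. Integrals are restricted to $r\le Re^{s/2}$; the contributions from that endpoint are $O(e^{-ce^s})$. By \eqref{perp}, the mean $a=\av v$ satisfies
$$a_{\tau\tau}+(2\beta-r^2/2)a_\tau+g(a)=f,\qquad f=r^2a_s+O\big((re^{-s/2})^{\delta_0}\big).$$
Put $\ve(s)=\|w_s\|+e^{-\delta_0s/8}$, and let $h(s)$ be the value of $|a|+|a_\tau|$ at $r=1$. Then $h\to0$, and
$$H(s):=\frac{E(w)-E(U)}{|S^{n-1}|}=\int e\,\varpi\,d\tau+o(\ve^2),\qquad e=\tfrac12a_\tau^2-G(a).$$
Since $H\to0$, \eqref{gk} gives $H\ge-Ce^{-s}=-o(\ve^2)$.

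We estimate $a$ at a fixed time. For $r\le1$, the quantity $z=z[r^\beta a]$ satisfies
$$|z_\tau|\lesssim(r^2+|a|)|z|+r^\beta|f|,\qquad\int_{r<1}r^\beta|f|\,d\tau\lesssim\ve .$$
Since $|a|\lesssim r^{-\beta}|z|$, Gronwall's lemma and a continuity argument give $|z|\lesssim h+\ve$ down to the radius where $r^\beta$ is a large multiple of $h+\ve$. Below that radius the same bound follows from $|z|\lesssim r^\beta$.

On each interval $[1,K]$, Gronwall's lemma gives $|a|+|a_\tau|\le C_K(h+\ve)$. For large $K$, multiply the equation by $a\varpi$ and integrate over $r>K$. Use $|g(a)|\lesssim|a|$ and the Hardy inequality
$$\int_{r>K}r^4a^2\varpi\,d\tau\lesssim\int_{r>K}a_\tau^2\varpi\,d\tau+K^2(a^2\varpi)|_{r=K}.$$
We get, with a constant independent of $K$,
\be\label{tail}
\int_{r>K}(a_\tau^2+r^2a^2)\varpi\,d\tau\lesssim\big((a^2+a_\tau^2)\varpi\big)\big|_{r=K}+\ve^2 .
\ee
Finally, multiplying the equation by $a_\tau\varpi$ gives
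\be\label{poh0}
2\beta\int_{r<\varrho}e\varpi\,d\tau=-\big(\varpi(\tfrac12a_\tau^2+G(a))\big)\big|_{r=\varrho}+\int_{r<\varrho}\big(\tfrac12r^2e+a_\tau f\big)\varpi\,d\tau .
\ee
For $\varrho\le1$ the last integral is $O(\varrho^2(h+\ve)^2+\ve(h+\ve))$. Together these bounds give $H\lesssim(h+\ve)^2$.

We claim that $h\lesssim\ve$. Otherwise $\ve/h\to0$ along a sequence, and $a/h$ converges in $C^1_{loc}$ to a nonzero solution $a_0$ of the linearized equation. It has finite weighted energy at infinity. Since $z_0=z[r^\beta a_0]$ satisfies $|\pp_\tau z_0|\lesssim r^2|z_0|$, it has a nonzero limit at $r=0$. By \eqref{tail} and integration by parts,
$$h^{-2}\int_{r>\varrho}e\varpi\,d\tau\to-\tfrac12(\varpi a_0\pp_\tau a_0)|_{r=\varrho}.$$
Adding \eqref{poh0} and using \eqref{zid}, we obtain
$$\limsup H/h^2\le-\frac1{4\beta}|z_0(\varrho)|^2+O(\varrho^2).$$
This is negative for small $\varrho$, contradicting $H\ge-o(\ve^2)$.

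Hence $H\lesssim\|w_s\|^2+e^{-\delta_0s/4}$. With \eqref{gk} this shows that $H$ and $\int_s^\infty\|w_s\|^2$ decay exponentially. Integrating $w_s$ proves the lemma.
\end{proof}

\begin{proof}[Proof of \eqref{power}]
Interpolate between Lemma \ref{l:exp} and the derivative bounds. For some small $c>0$ we get $|v|\lesssim e^{-cs}$ when $e^{-cs}\le|y|\le\sqrt{cs}$. In the original variables this gives $|v|\lesssim r^{c'}$ when $r\ge|t|^{1/2+c}$ and $|t|\ge Cr^2/|\log r|$.

For later times, note that $u-U$ solves a heat equation with potential $O(r^{-2})$ in the annulus $r/2<|x|<2r$. It is $O(r^{c'-m})$ at time $-Cr^2/|\log r|$, and $O(r^{-m})$ on the lateral boundary. Over a time interval of length $Cr^2/|\log r|$, the lateral boundary contributes $O(r^{-m}e^{-c''|\log r|})$ at $|x|=r$. So the bound persists with a smaller power. The gradient bound follows by interpolation, after decreasing $\delta_0$ and $c_0$.
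\end{proof}

\section{Solving the outer problem in complex time}\label{s:outer}

We fix the constants
$$\nu=\sqrt{2n-\omega^2}=\sqrt{\beta^2+4+2m},\qquad\delta_*=\min\Big\{\frac12,\frac{\nu-\beta}2\Big\},\qquad\epsilon=\frac1{10}\min\Big\{1,\frac\omega\beta\Big\}.$$
Note that $\nu>\max\{\beta,2\}$. We also fix $\delta>0$ with
\be\label{delta}
3\delta<\delta_0,\qquad6\delta<c_0\delta_* .
\ee
All functions in this section are even in $x$.

\medskip
{\it Removing the core.} Decrease $R$, so that $4R\le1$ and, by \eqref{power}, $|z[\varphi]|<r^{\beta+2\delta}$ for $|t|^{1/2+c_0}\le r\le4R$. Let $\rho_0(t)$ be the largest $r\le4R$ with $|z[\varphi](r,t)|\ge r^{\beta+2\delta}$. It exists because $v\to-L$ as $r\to0$, and it is upper semicontinuous. Put
\be\label{rho}
\rho(t)^2=\max_{t'}\big(\rho_0(t')^2-|t-t'|\big).
\ee
Then $\rho^2$ is $1$-Lipschitz and $0<\rho_0\le\rho\lesssim|t|^{1/2+c_0}$. Moreover $|v|+r|\nabla v|\lesssim r^{2\delta}$ for $\rho\le r\le4R$, and we may assume $|v|\le L/4$ there. Define
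$$Z(t)=\max_{\rho\le r\le2\rho}|z[\varphi]|,\qquad\Lambda(t)=\rho^{\beta+3\delta},\qquad\mathsf Z=Z+\Lambda\lesssim\rho^{\beta+2\delta}.$$

Let $\tilde\varphi=\chi(r/\rho)\varphi$, where $\chi$ is smooth, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Then $\tilde\varphi_t=A\tilde\varphi+N(\tilde\varphi)+S$, where $S$ is supported in $\rho\le r\le2\rho$. By \eqref{perp},
\be\label{S}
|S|\lesssim\rho^{-2}\mathsf Z,\qquad|S^\perp|\lesssim\rho^{\beta+\delta_0-2}.
\ee

Take radial cut-offs with $\chi_1=1$ on $B_R$, $\chi_1=0$ outside $B_{2R}$, $\chi_2=1$ on $B_{3R}$ and $\chi_2=0$ outside $B_{4R}$. The pair $Y=(Y_1,Y_2)=(\chi_2\tilde\varphi,(1-\chi_1)u)$, defined on $\R^n$ and $\Omega$ respectively, solves
$$\big((\pp_t-A)Y_1,\ (\pp_t-\Delta)Y_2\big)=\FF(Y)+(S,0).$$
Here, with $\hat\varphi=r^\gamma(Y_2-U)$ and $\hat u=U+r^{-\gamma}Y_1$,
$$\FF_1=\begin{cases}N(Y_1),&r<3R,\\ \chi_2N(\hat\varphi)-[A,\chi_2]\hat\varphi,&r\ge3R,\end{cases}\qquad
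\FF_2=\begin{cases}(1-\chi_1)\hat u^p+[\Delta,\chi_1]\hat u,&r\le2R,\\ Y_2^p,&r>2R.\end{cases}$$

\medskip
{\it Norms.} For dyadic $r$, let $|f|_r$ and $\|Y\|_r$ be the suprema of $|f_1|$ and of $|Y_1|+|x||\nabla Y_1|$ on $r\le|x|\le2r$. For $r=1$ we add $\|f_2\|_\infty$ and $\|Y_2\|_{C^1}$, respectively. We always require $Y_2=0$ on $\pp\Omega$. Put
$$\|Y\|_{X_a}=\sup_rr^{-\beta-a}\|Y\|_r,\qquad\|f\|_{X'_b}=\sup_rr^{2-\beta-b}|f|_r,\qquad[f]=\sum_rr^2|f|_r .$$
By Hopf's lemma, $u\gtrsim\operatorname{dist}(x,\pp\Omega)$ up to the blow-up time. So $\FF$ is a bounded holomorphic map into $X'_{2\delta}$ on a complex ball of $X_\delta$ about $Y(t)$, whose radius and bound do not depend on $t$. In this ball,
\be\label{lip}
[\FF(Y)-\FF(Y')]\lesssim\sum_{r\le1}r^\delta\|Y-Y'\|_r .
\ee

\medskip
{\it The linear problem.} The radial part of $A$ has no propagator that preserves these spaces. We use instead a left inverse of $\pp_t-A$ that discards the oscillating mode and records it in a scalar function $\Sigma$. Let
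$$\Sec=\Big\{\zeta\ne0:\ \re\zeta\ge\frac\epsilon2|\im\zeta|\Big\},\qquad q_r(t)=r^{-2}\Big(1+\frac r{\sqrt t}\Big)\Big(1+\frac t{r^2}\Big)^{-1-\nu/2}.$$

\begin{lemma}\label{l:kernel}
There are operators $\GG(\zeta)$ and a function $k(\zeta,r)$, holomorphic for $\re\zeta>0$ and real for $\zeta>0$, with the following properties. The first component of $\GG$ commutes with spherical means. The estimates hold for $|\zeta|\le1$ in any closed subsector, in particular in $\Sec$.

{\rm(a)} $\displaystyle\|\GG(\zeta)f\|_r\lesssim q_r(|\zeta|)\sum_{r'}\Big(1+\frac{r'^2}{r^2+|\zeta|}\Big)^{-\nu}r'^2|f|_{r'}$.

{\rm(b)} $|k|\lesssim1$, and $k=c_*r^{i\omega}\zeta^{-i\omega/2}+\bar c_*r^{-i\omega}\zeta^{i\omega/2}+O(r^2/|\zeta|)$ with $c_*\ne0$.

{\rm(c)} Let $f$ vanish before some time, and put
$$Y=\int^t\GG(t-t')f(t')\,dt',\qquad\Sigma(t)=\int^t\!\!\int_0^\infty k(t-t',r)\av{f_1}(r,t')\,r\,dr\,dt' .$$
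Then $(\pp_t-A)Y_1=f_1-\mathsf E$, where $\mathsf E$ is radial with Laplace transform $\mu^2\mathsf e(\sqrt\mu\,r)\hat\Sigma(\mu)$. The function $\mathsf e(\xi)$ is holomorphic for $\re\xi>0$. In closed subsectors it is bounded and decays exponentially, and so do its derivatives $(\xi\pp_\xi)^j\mathsf e$.

{\rm(d)} Let $f=((\pp_t-A)V_1,(\pp_t-\Delta)V_2)$, where $V$ vanishes before some time and $V_1$ has compact support in $\R^n\setminus\{0\}$. Then $Y=V$ and $\Sigma=0$.
\end{lemma}

\begin{proof}
On the second component, $\GG$ is the Dirichlet heat semigroup. It is analytic in the right half-plane and maps $L^\infty$ to $C^1$ with norm $O(|\zeta|^{-1/2})$ \cite{lun}. For Bessel functions we refer to \cite{wat}. We write $t=|\zeta|$.

\emph{Nonradial part.} On spherical harmonics of degree $l\ge2$ we use the heat kernel
\be\label{weber}
\frac1{2\zeta}\,e^{-(r^2+r'^2)/4\zeta}\,I_{\nu_l}\Big(\frac{rr'}{2\zeta}\Big),\qquad\nu_l^2=l(l+n-2)-\omega^2\ge\nu^2,
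\ee
with respect to $r'dr'$. The power series for $|\xi|\le1$ and Schl\"afli's integral for $|\xi|\ge1$ give
$$|I_{\nu_l}(\xi)|\lesssim\min\{|\xi|^\nu,|\xi|^{-1/2}\}e^{\re\xi},\qquad\text{uniformly in }l.$$
As an operator on $L^2(S^{n-1})$, the kernel is therefore bounded by
$$Ct^{-1}\min\{(rr'/t)^\nu,(rr'/t)^{-1/2}\}e^{-c(r-r')^2/t}.$$
This yields (a) for the $L^2(S^{n-1})$ norm on each sphere. Along a ray $\arg\zeta=\text{const}$ the equation is a parabolic system. Local estimates on an annulus of size $r$ upgrade the bound to the norm $\|\cdot\|_r$. We apply them on a time interval of length $r^2/2$ if $t\ge r^2$, and from the initial time if $t\le r^2$.

\emph{Radial part.} Let $I=\frac12(I_{i\omega}+I_{-i\omega})$ and $K=K_{i\omega}$. Let $P$ be a Taylor polynomial of degree at least $\nu$ of $e^\xi\xi^{-i\omega}I_{i\omega}(\xi)$, and let $P^*$ have the conjugate coefficients. Put
$$\tilde I(\xi)=\tfrac12e^{-\xi}\big(\xi^{i\omega}P(\xi)+\xi^{-i\omega}P^*(\xi)\big),\qquad\text{so that}\qquad|I-\tilde I|\lesssim|\xi|^\nu e^{|\xi|}.$$
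We define the radial kernel of $\GG$, and the function $k$, as the inverse Laplace transforms of
$$I\big(\sqrt\mu\min\{r,r'\}\big)K\big(\sqrt\mu\max\{r,r'\}\big)-\tilde I(\sqrt\mu\,r)K(\sqrt\mu\,r')\qquad\text{and}\qquad\mu^{-1}K(\sqrt\mu\,r).$$
We invert along two rays close to the negative axis, joined by the arc $|\mu|=1/t$.

For $t\le r^2$, the first term gives \eqref{weber} with $I$ in place of $I_{\nu_l}$. The second term gives $O(t^{-1}e^{-c(r+r')/\sqrt t})$.

For $t\ge r^2$, write the transform as $(I-\tilde I)(\sqrt\mu\,r)K(\sqrt\mu\,r')$ plus, when $r'<r$, the term
$$I(\sqrt\mu\,r')K(\sqrt\mu\,r)-I(\sqrt\mu\,r)K(\sqrt\mu\,r').$$
The latter is entire in $\mu$, of order $1/2$, and contributes nothing. The former contributes $O(t^{-1}(r/\sqrt t)^\nu e^{-cr'/\sqrt t})$. Radial derivatives are estimated in the same way. This proves (a).

Part (b) follows from $K(\xi)=\frac12\Gamma(-i\omega)(\xi/2)^{i\omega}+\frac12\Gamma(i\omega)(\xi/2)^{-i\omega}+O(|\xi|^2)$. The first term of the transform is a Green function of $\mu-A$. This gives (c), with $\mu\,\mathsf e(\sqrt\mu\,r)=(\mu-A)\tilde I(\sqrt\mu\,r)$. Part (d) follows by integration by parts, since $(\mu-A)K(\sqrt\mu\,r)=0$.
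\end{proof}

Summing in (a), and separating the cases $r^2\le|\zeta|$ and $r^2\ge|\zeta|$, we obtain
\be\label{strong}
\|\GG(\zeta)\|_{X'_b\to X_a}\lesssim|\zeta|^{(b-a)/2-1}\qquad\text{for }0\le a\le\delta_*,\ \ 0\le b\le a+1,
\ee
and
\be\label{weak}
\|\GG(\zeta)f\|_r\lesssim q_r(|\zeta|)[f],\qquad\int_0^\infty q_r\,dt\lesssim1,\qquad\sum_{r\le1}r^\delta q_r(t)\lesssim t^{\delta/2-1}.
\ee

\medskip
{\it Switching off the core.} Multiply $Y$ by a cut-off in time and apply (d). For $t$ near $0$ we get $Y(t)=\int^t\GG(t-t')f(t')dt'$. Here $f$ is bounded in $X'_{2\delta}$, and it equals $\FF(Y)+(S,0)$ for $t$ near $0$. For $t_1<0$ consider the equation
\be\label{volt}
Y^{t_1}(\zeta)=\int^{t_1}\GG(\zeta-t')f(t')\,dt'+\int_{t_1}^\zeta\GG(\zeta-\zeta')\FF(Y^{t_1}(\zeta'))\,d\zeta' .
\ee
Define $\Sigma_{t_1}(\zeta)$ by the same formula, with $\GG(\zeta)f$ replaced by $\int k(\zeta,r)\av{f_1}r\,dr$. For real $t\le t_1$ we put $Y^{t_1}=Y$ and $\Sigma_{t_1}=0$, in agreement with (d).

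\begin{prop}\label{p:outer}
There is $t_0<0$ such that, for all $t_1\in[t_0,0)$, equation \eqref{volt} has a solution on
$$\Sec_{t_1}=\{\zeta\in t_1+\Sec:\ |\zeta-t_1|\le4|t_0|\}.$$
It is holomorphic inside, uniformly bounded in $X_\delta$, and real for real $\zeta$. The function $\Sigma_{t_1}$ is holomorphic and uniformly bounded there. Moreover:

{\rm(i)} $\|Y^{t_1}(\zeta)\|_{X_{\delta_*}}\lesssim|\zeta-t_1|^{(\delta-\delta_*)/2}$.

{\rm(ii)} Let $D=[\FF(Y)-\FF(Y^{t_1})]$. In the norm of $L^2(t_1,t_2)$ or of $L^\infty(t_1,t_2)$, for $t_2<0$ and uniformly in $r$,
$$\|D\|\lesssim(t_2-t_1)^{\delta/2}\|\mathsf Z\|,\qquad\big\|\,\|Y-Y^{t_1}\|_r\big\|\lesssim\|\mathsf Z\|,\qquad\big\|\,\|(Y_1-Y_1^{t_1})^\perp\|_r\big\|\lesssim\|D+\rho^{\beta+\delta_0}\| .$$

{\rm(iii)} Let $\mathsf a(t)=c_*\int\av S\,r^{1+i\omega}dr$, so that $|\mathsf a|\lesssim\mathsf Z$. For $t_1<t_2$ and $\zeta\in\Sec_{t_1}\cap\Sec_{t_2}$,
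$$\Sigma_{t_2}(\zeta)-\Sigma_{t_1}(\zeta)=\int_{t_1}^{t_2}\Big(\mathsf a(t)(\zeta-t)^{-i\omega/2}+\overline{\mathsf a(t)}(\zeta-t)^{i\omega/2}+O(\mathsf Z(t)\mathsf r(t,\zeta))\Big)dt,$$
where $\mathsf r=|\zeta-t|^{\delta/2}+\min\{1,\rho(t)^2/|\zeta-t|\}$. In particular
\be\label{Sdiff}
|\Sigma_{t_2}(\zeta)-\Sigma_{t_1}(\zeta)|\lesssim\int_{t_1}^{t_2}\mathsf Z\,dt .
\ee
\end{prop}

\begin{proof}
By \eqref{strong}, $\|\GG(\zeta)\|_{X'_{2\delta}\to X_\delta}\lesssim|\zeta|^{\delta/2-1}$. Together with Cauchy's estimate for $\GG'$, this shows that the first term in \eqref{volt} is within $C|\zeta-t_1|^{\delta/2}$ of $Y(t_1)$ in $X_\delta$. For small $|t_0|$, the right-hand side is therefore a contraction on the holomorphic functions with values in a small ball about $Y(t_1)$. This gives existence.

(i) We show $\|Y^{t_1}(\zeta)\|_{X_a}\lesssim|\zeta-t_1|^{(\delta-a)/2}$ by induction, starting from $a=\delta$. By \eqref{strong} with $b=2\delta$, the first term in \eqref{volt} satisfies this bound for all $a\in[\delta,\delta_*]$. Also $\|\FF(Y^{t_1})\|_{X'_{a+\delta}}\lesssim1+\|Y^{t_1}\|_{X_a}$. By \eqref{strong}, the bound for $a$ then implies the bound for $\min\{a+\delta/2,\delta_*\}$.

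(ii), (iii) By Cauchy's theorem, we may integrate in \eqref{volt} along $[t_1,t_2]\cup[t_2,\zeta]$, for both $Y^{t_1}$ and $Y^{t_2}$. On this path, distance is comparable to arc length. Put $D=[\FF(Y^{t_2})-\FF(Y^{t_1})]$, which agrees on $[t_1,t_2]$ with the function in (ii). By \eqref{S}, \eqref{lip} and \eqref{weak}, at each point $\zeta'$ of the path,
$$D(\zeta')\lesssim\int_{t_1}^{\zeta'}|\zeta'-\zeta''|^{\delta/2-1}\big(D+\mathsf Z\,1_{[t_1,t_2]}\big)(\zeta'')\,|d\zeta''| .$$
By iteration, the same bound holds without $D$ on the right. Young's inequality and \eqref{weak} now give (ii).

The integral of $D$ along the path is at most $C\int_{t_1}^{t_2}|\zeta-t|^{\delta/2}\mathsf Z\,dt$. Since $k$ is bounded, this controls the contribution of $\FF$ to $\Sigma_{t_2}-\Sigma_{t_1}$. Lemma \ref{l:kernel}(b) gives the contribution of $S$, and (iii) follows.
\end{proof}

\section{Finding the outer relation}\label{s:relation}

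{\it Choice of scales.} Regard $Z$ and $\Lambda$ as functions of $s=-\log|t|\ge s_0=-\log|t_0|$. Put
$$B(s)^2=\int_s^\infty Z^2\,ds'+\sup_{s'\ge s}\Lambda^2,\qquad\kappa_\infty=\liminf_{s\to\infty}\frac{-\log B(s)}s .$$
The function $B$ is positive, continuous and nonincreasing. Since $\mathsf Z\lesssim|t|^{\beta/2+\delta}$, we have $\beta/2<\kappa_\infty\le\infty$.

\begin{lemma}\label{l:select}
There are sequences $s_j\to\infty$, $\kappa_j\to\kappa_\infty$ and $\epsilon_j\to0$ such that $\kappa_j\le\log^2B(s_j)$ and
\be\label{major}
B(s)\le2B(s_j)e^{-\sigma}\cosh(\epsilon_j\sigma)\qquad\text{for all }s\ge s_0,\quad\sigma=\kappa_j(s-s_j).
\ee
If $\kappa_\infty<\infty$ then $\kappa_j=\kappa_\infty$. If $\kappa_\infty=\infty$ then $\epsilon_j=0$.
\end{lemma}

\begin{proof}
If $\kappa_\infty<\infty$, the function $f=\log B+\kappa_\infty s$ satisfies $\limsup f/s=0$. Given $\epsilon'>0$, choose a large $s'$ with $f(s')\ge-\epsilon's'/4$. Let $s_j$ maximize $f(s)-\epsilon'|s-s'|$. Then $s_j\ge s'/2$ and $f(s)\le f(s_j)+\epsilon'|s-s_j|$. We let $\epsilon'\to0$.

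If $\kappa_\infty=\infty$, let $f$ be the convex envelope of $-\log B$. It is finite and superlinear. It cannot satisfy $f'\ge f^2$ for almost all large $s$, since it would blow up. So there are arbitrarily large points where $f'\le f^2$. The tangent line at such a point touches $-\log B$ there or further to the right. Take $s_j$ to be that contact point and $\kappa_j$ the slope.
\end{proof}

We mostly drop the index $j$, pass to subsequences freely, and write $o(1)$ for $j\to\infty$. Put
$$t_*=-e^{-s_j},\qquad\ell^2=|t_*|/\kappa,\qquad Z_*=\sqrt\kappa\,B(s_j),\qquad t(\sigma)=t_*e^{-\sigma/\kappa}.$$
By \eqref{major},
\be\label{uloc}
\mathsf b(\sigma):=\frac{e^\sigma\,\mathsf Z(t(\sigma))}{Z_*\cosh(\epsilon_j\sigma)}\qquad\text{satisfies}\qquad\int_\sigma^{\sigma+1}\mathsf b^2\lesssim1 .
\ee
On bounded intervals of $\sigma$ we have $\Lambda\lesssim B(s_j)$, and hence $\kappa\lesssim\log^2\rho$. Together with $\rho\lesssim|t|^{1/2+c_0}$ and $c_0<\frac14$, this gives on such intervals, for large $j$,
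\be\label{small}
\rho^{\beta+3\delta}\lesssim Z_*,\qquad\rho/\ell\le\rho^{c_0}.
\ee
By \eqref{uloc}, there is a weak limit in $L^2_{loc}(\R)$,
\be\label{b}
b=\lim_{j\to\infty}e^{(1+i\omega/2\kappa)\sigma}\,\ell^{-i\omega}\mathsf a(t(\sigma))/Z_*,\qquad\text{and}\qquad\sup_\sigma\int_\sigma^{\sigma+1}|b|^2<\infty .
\ee
We use the Fourier transform $\hat f(\eta)=\int fe^{i\eta\sigma}d\sigma$. Let $\eta_0=0$ if $\kappa_\infty<\infty$, and $\eta_0=2\epsilon$ otherwise.

\begin{prop}\label{p:relation}
{\rm(i)} As distributions on $(\eta_0,\infty)$, we have $\hat b=\mathsf m\,\hat{\bar b}$. Here $\mathsf m$ is smooth, $|\mathsf m|\le1$, and $\mathsf m^{(k)}(\eta)=O(\eta^{-k})$ as $\eta\to\infty$.

{\rm(ii)} For each $K$, with $t_1=t(-K)$, we have $|\Sigma_{t_1}(t(\sigma))|\le C_K\ell^2Z_*$ for all complex $\sigma$ with $|\re\sigma|\le K-1$ and $|\im\sigma|\le\min\{1,\beta\}$.
\end{prop}

\begin{proof}
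\emph{Step 1: growth near the blow-up time.} Put
$$W(\sigma)=\frac{e^{(1+1/\kappa)\sigma}}{\cosh(\epsilon_j\sigma)},\qquad M(t)=\sup\{|\Sigma_t(\zeta)|:\ \zeta\in\Sec_t,\ |\zeta|\le|t|\}.$$
We claim that $M(t(\sigma))\le C_j/W(\sigma)$ for each fixed $j$.

The function $\Sigma_t$ is holomorphic in $|\zeta|\le|t|/2$. Since $\Sigma_{t'}(t')=0$, \eqref{Sdiff} gives $|\Sigma_t|\lesssim\int_t^0\mathsf Z$ on the real segment $[t,0)$. On the disc $|\zeta|\le\vartheta|t|$, $\vartheta\le1/4$, it differs from its Taylor polynomial of degree less than $k$ by at most $C_k\vartheta^kM(t)$. That polynomial is controlled on the disc by its values on $[-\vartheta|t|,0]$. Using \eqref{Sdiff} again, we get
$$M(\vartheta t)\le C_k\vartheta^kM(t)+C_k\int_t^0\mathsf Z\,dt' .$$
By \eqref{major}, the last integral is at most $C_j/W(\sigma)$. Take $k>2\kappa+2$ and then $\vartheta$ small. Iteration proves the claim.

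\emph{Step 2: integration along loops.} Consider the path
$$\Gamma=\{\epsilon\min\{h,2\pi\kappa-h\}+ih:\ 0\le h\le2\pi\kappa\}.$$
As $\sigma'$ runs over $\Gamma$, the point $t(\sigma+\sigma')$ starts at $t(\sigma)$, goes once around the blow-up time $0$, and returns to $t(\sigma)$. It stays in $\Sec_{t(\sigma)}$, because $\re(1-e^{-\sigma'/\kappa})\ge\epsilon|\im(1-e^{-\sigma'/\kappa})|$. Along $\Gamma$ we have $|W(\sigma+\sigma')|\lesssim W(\sigma)e^{\epsilon h}$.

Let $\Theta$ be holomorphic in the strip $0\le\im\sigma\le2\pi\kappa$, and assume
\be\label{Theta}
\int_\Gamma|\Theta(\sigma+\sigma')|e^{\epsilon h}|d\sigma'|\lesssim(1+\sigma^2)^{-1}.
\ee
Define
$$\mathcal I(\sigma)=\frac1{\ell^2Z_*}\int_{\sigma+\Gamma}\Theta(\sigma'')W(\sigma'')\,\Sigma_{t(\sigma)}(t(\sigma''))\,d\sigma'' .$$
By Step 1, $\mathcal I(\sigma)\to0$ as $\sigma\to\infty$. At $\sigma_0=\kappa(s_0-s_j)$, \eqref{major} gives $W(\sigma_0)\lesssim\sqrt\kappa\,\ell^2Z_*$. Hence $|\mathcal I(\sigma_0)|\lesssim\sqrt\kappa/\sigma_0^2=o(1)$.

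When we differentiate $\mathcal I$, the motion of the path contributes nothing. This follows from Cauchy's theorem, because $\Sigma_t(t)=0$ at both endpoints. Only the dependence of $\Sigma_t$ on $t$ remains, and it is given by Proposition \ref{p:outer}(iii). Since $dt=\ell^2e^{-\sigma/\kappa}d\sigma$, for almost every $\sigma$ we obtain
\be\label{Iprime}
\mathcal I'(\sigma)=\frac{e^{-\sigma/\kappa}}{Z_*}\int_\Gamma(\Theta W)(\sigma+\sigma')\Big(\mathsf a\,(\zeta-t)^{-i\omega/2}+\bar{\mathsf a}\,(\zeta-t)^{i\omega/2}+O(\mathsf Z\mathsf r)\Big)d\sigma' .
\ee
Here $t=t(\sigma)$ and $\zeta-t=\ell^2e^{-\sigma/\kappa}\kappa(1-e^{-\sigma'/\kappa})$. In particular $|\mathcal I'|\lesssim\mathsf b(\sigma)(1+\sigma^2)^{-1}$. Moreover $\int_{\sigma_0}^\infty\mathcal I'=o(1)$.

\emph{Step 3: proof of {\rm(i)}.} Take $\Theta(\sigma)=\int f(\eta)e^{i\eta\sigma}d\eta$ with $f\in C_c^\infty(\eta_0,\infty)$. Then \eqref{Theta} holds uniformly in $j$. By \eqref{small}, $\mathsf r\to0$ for fixed $\sigma$ and $h$ away from the ends of the path, uniformly for bounded $\sigma$. Pass to the limit in the integral of \eqref{Iprime}, using \eqref{uloc} and \eqref{b}. We find $J_+\hat b+J_-\hat{\bar b}=0$ on $(\eta_0,\infty)$, where
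$$J_\pm(\eta)=\lim_{j\to\infty}\int_\Gamma e^{(1+1/\kappa+i\eta)\sigma'}\big(\kappa(1-e^{-\sigma'/\kappa})\big)^{\mp i\omega/2}d\sigma' .$$
We put $\mathsf m=-J_-/J_+$ and compute it. In the formulas below, $\Gamma(\cdot)$ is Euler's function.

If $\kappa_\infty=\infty$, the path tends to the ray $(\epsilon+i)\R_+$. Hence
$$J_\pm=\Gamma(1\mp i\omega/2)\,(-1-i\eta)^{-1\pm i\omega/2},\qquad-\pi<\arg(-1-i\eta)<-\pi/2 .$$
Thus $|\mathsf m|=e^{\omega\arg(-1-i\eta)}<1$.

If $\kappa=\kappa_\infty<\infty$, let $\xi=\kappa+1+i\kappa\eta$. The integral is an entire function of $\xi$. For $\re\xi<0$, deform the path onto the two edges of the strip and use Euler's beta integral. This gives
$$J_\pm=\kappa^{1\mp i\omega/2}\,(1-e^{2\pi i\xi})\,\frac{\Gamma(-\xi)\,\Gamma(1\mp i\omega/2)}{\Gamma(1-\xi\mp i\omega/2)} .$$
So $J_+\ne0$ for $\eta>0$, and
$$|\mathsf m|=\frac{|\Gamma(-\kappa-i\kappa\eta-i\omega/2)|}{|\Gamma(-\kappa-i\kappa\eta+i\omega/2)|}\le1,$$
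because $|\Gamma(x+iy)|$ is a decreasing function of $|y|$. The bounds on the derivatives follow from Stirling's formula.

\emph{Step 4: proof of {\rm(ii)}.} Let $|\re\sigma_1|\le K-1$ and $0<\im\sigma_1\le\min\{1,\beta\}$. We repeat Step 2 with
$$\Theta(\sigma)=\frac{e^{2i\epsilon\sigma}}{(\sigma-\sigma_1)(\sigma-\sigma_1+2i)^2},$$
which has one pole in the strip. The path $\sigma+\Gamma$ crosses the pole once, at $\sigma=\sigma_2:=\re\sigma_1-\epsilon\im\sigma_1$. There $\mathcal I$ jumps by $2\pi i$ times the residue.

Estimate \eqref{Theta} holds with an extra factor $1+\log_+(1/|\sigma-\sigma_2|)$, which is locally square integrable. By \eqref{uloc}, $\int|\mathcal I'|\le C_K$ away from the jump. The values at both ends are bounded as before. So the residue is bounded, that is,
$$|\Sigma_{t(\sigma_2)}(t(\sigma_1))|\le C_K\ell^2Z_* .$$
By \eqref{Sdiff} and \eqref{uloc} we may replace $t(\sigma_2)$ by $t_1$. Reflection and continuity cover $\im\sigma_1\le0$.
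\end{proof}

\section{Analysis of the inner problem}\label{s:inner}

We work on an arbitrary bounded interval $I$ of values of $\sigma$. Take $t_1=t(-K)$ with $K$ large compared to $I$. We shrink $I$ slightly when interior estimates require it. Constants may depend on $K$.

We rescale $x\mapsto\ell x$ and $t\mapsto t_*+\ell^2t$, keeping the letters $r,\tau,t$ for the new variables. On $I$ we have $dt\asymp d\sigma$. Put
$$\hat\rho=\rho/\ell,\qquad v^0=(\ell r)^{-\beta}Y_1^{t_1},\qquad\phi=\frac{\varphi-Y_1^{t_1}}{Z_*},\qquad\tilde\phi=\frac{\tilde\varphi-Y_1^{t_1}}{Z_*}.$$
For $r\le2$ we have
\be\label{eqphi}
\phi_t=A\phi+\mathsf N+\mathsf E,\qquad\mathsf N=\ell^2\big(N(\varphi)-N(Y_1^{t_1})\big)/Z_* ,
\ee
where $\mathsf E$ is the residual of Lemma \ref{l:kernel}(c), multiplied by $\ell^2/Z_*$. We collect the bounds that we need.

First, Proposition \ref{p:outer}(i) and Cauchy's estimate give
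\be\label{v0}
|v^0|+r|\nabla v^0|+|v^0_t|\lesssim\ell^\delta r^{\delta_*}.
\ee

Second, $\mathsf E$ is bounded, together with all its derivatives with respect to $\pp_t$ and $r\pp_r$. To see this, note that $\Sigma_{t_1}/(\ell^2Z_*)$ vanishes before $t_1$ and is bounded afterwards, by \eqref{Sdiff}. Near $I$ it has bounded derivatives of all orders, by Proposition \ref{p:relation}(ii). Split it into a smooth compactly supported part and a part that vanishes near $I$. For the first part, the multiplier $\mu^2\mathsf e(\sqrt\mu\,r)$ has polynomial growth on the imaginary axis, uniformly in $r$. For the second part, the kernel is smooth and bounded at positive time distance, by the contour formula.

Third, Proposition \ref{p:outer}(ii), \eqref{uloc} and $\delta_0>3\delta$ give, uniformly for dyadic $r\le2$,
\be\label{L2}
\int_I\|\tilde\phi\|_r^2\,dt\lesssim1,\qquad\int_I\|\tilde\phi^\perp\|_r^2\,dt=o(1),\qquad\int_I\Big(\int_{\hat\rho}^1\av{|\mathsf N|}\,r\,dr\Big)^2dt=o(1).
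\ee

Finally, in the core $r\le2\hat\rho$ we only know that $v$ and $r\nabla v$ are bounded. There \eqref{small} gives
$$|\phi|+r|\nabla\phi|\lesssim(\ell r)^\beta/Z_*\lesssim\rho^{-3\delta}.$$
By \eqref{delta} and \eqref{small}, $\hat\rho^{\delta_*}\rho^{-6\delta}\to0$. Hence, for $0<\varrho\le1$,
\be\label{weight}
\int_I\int_{r<\varrho}r^{\delta_*}\av{\phi^2+r^2|\nabla\phi|^2}\,d\tau\,dt\lesssim\varrho^{\delta_*}+o(1).
\ee

By interior estimates, $\phi$ converges in $C^\infty_{loc}(\{0<r<2\}\times I)$ to a radial function $\phi_\infty$. It solves $\pp_t\phi_\infty=A\phi_\infty+\mathsf E_\infty$. We write
$$z_\varrho(t)=z[\phi_\infty](\varrho,t),\qquad\mathcal D_\varrho(t)=\int_0^\varrho\av{\phi_t^2}\,r\,dr .$$

\begin{lemma}\label{l:energy}
For $\chi\in C_c^\infty(I)$ and $0<\varrho\le1$,
$$\limsup_{j\to\infty}\frac12\int\chi^2\mathcal D_\varrho\,dt\le\int\chi^2\Big(\frac1{4\beta}\frac d{dt}|z_\varrho|^2-\frac1{2\omega}\im(\bar z_\varrho\dot z_\varrho)\Big)dt+C_\chi\varrho^{\delta_*}.$$
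\end{lemma}

\begin{proof}
Let $\xi=r^{-\beta}\phi$ and $\ve=Z_*\ell^{-\beta}$, so that $v=v^0+\ve\xi$. Put
$$Q(\xi;x,t)=\ve^{-2}\big(G(v^0+\ve\xi)-G(v^0)-\ve g(v^0)\xi\big).$$
By \eqref{ef},
$$r^2\xi_t-r^{2-\beta}\mathsf E=\xi_{\tau\tau}+2\beta\xi_\tau+\Delta_S\xi+Q_\xi .$$
Since $L+v^0\ge L/2$ and $L+v$ is nonnegative and bounded, \eqref{v0} shows that the derivatives of $Q$ at fixed $\xi$ satisfy $|Q_t|+|Q_\tau|\lesssim r^{\delta_*}\xi^2$. Put
$$e=\tfrac12\xi_\tau^2+\tfrac12|\nabla_S\xi|^2-Q,\qquad\mathcal E(t)=\int_{r<\varrho}\av e\,r^{2\beta}d\tau .$$
Multiplying the equation by $r^{2\beta}\xi_t$ and by $r^{2\beta}\xi_\tau$ gives the energy and Pohozaev identities
\begin{align*}
\dot{\mathcal E}&=\varrho^{2\beta}\av{\xi_\tau\xi_t}|_{r=\varrho}-\mathcal D_\varrho+\int_{r<\varrho}\av{r^2\mathsf E\phi_t-r^{2\beta}Q_t}\,d\tau,\\
2\beta\mathcal E&=-\varrho^{2\beta}\av{\xi_\tau^2-e}|_{r=\varrho}+\int_{r<\varrho}\av{r^2(\phi_t-\mathsf E)(\phi_\tau-\beta\phi)+r^{2\beta}Q_\tau}\,d\tau .
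\end{align*}
There are no contributions from $r=0$, since for fixed $j$ the function $\xi$ and the derivatives involved are bounded.

Multiply the first identity by $\chi^2$, integrate by parts in time, and substitute the second. By Young's inequality and \eqref{weight}, the remaining interior integrals total at most $\frac12\int\chi^2\mathcal D_\varrho+C_\chi\varrho^{\delta_*}+o(1)$.

On $r=\varrho$ both $v$ and $v^0$ tend to zero, so $Q\to\frac12g'(0)\xi^2$. By \eqref{zid}, $\varrho^{2\beta}\av{\xi_\tau^2-e}\to\frac12|z_\varrho|^2-\beta\varrho^{2\beta}\xi\xi_\tau$. The boundary terms therefore converge to the integral of $\chi^2$ times
$$\frac1{4\beta}\frac d{dt}|z_\varrho|^2+\frac12\varrho^{2\beta}(\xi_\tau\xi_t-\xi\xi_{\tau t})=\frac1{4\beta}\frac d{dt}|z_\varrho|^2-\frac1{2\omega}\im(\bar z_\varrho\dot z_\varrho).\qedhere$$
\end{proof}

Taking $\varrho=1$, we see that $\int_I\mathcal D_1\,dt\lesssim1$.

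\begin{lemma}\label{l:trace}
There is $z_\infty\in H^{1/2}_{loc}(\R)$, regarded as a function of $\sigma$, such that:

{\rm(i)} $Z/Z_*\to|z_\infty|$ in $L^2_{loc}$;

{\rm(ii)} $b=ic_*e^{(1+i\omega/2\kappa_\infty)\sigma}z_\infty$;

{\rm(iii)} for all real $\chi\in C_c^\infty(\R)$,
$$\int\chi^2\im(\bar z_\infty z_\infty')\,d\sigma\le-\frac\omega{2\beta}\int(\chi^2)'|z_\infty|^2\,d\sigma .$$
\end{lemma}

\begin{proof}
By \eqref{z},
$$z_\varrho-z_{\varrho/2}=i\int_{\varrho/2}^\varrho r^{1+i\omega}(\pp_t\phi_\infty-\mathsf E_\infty)\,dr .$$
Use $\iint|\pp_t\phi_\infty|^2r\,dr\,dt<\infty$ and interior estimates for $\pp_t\phi_\infty$. For dyadic $\varrho$, this difference has norm at most $\varrho\,d_\varrho$ in $L^2(I)$, and at most $d_\varrho/\varrho$ in $H^1(I)$, where $\sum d_\varrho^2<\infty$. By real interpolation, $z_\varrho$ converges in $H^{1/2}(I)$ to a limit $z_\infty$. Letting $\varrho\to0$ in Lemma \ref{l:energy} gives (iii), which is invariant under changes of the time variable.

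Next integrate \eqref{z} for $\phi$ between $r\in[\hat\rho,2\hat\rho]$ and $\varrho$. By \eqref{eqphi} and \eqref{L2},
$$\Big\|\max_{\hat\rho\le r\le2\hat\rho}\big|z[\phi](r)-z[\phi](\varrho)\big|\Big\|_{L^2(I)}\lesssim\varrho+o(1).$$
For $r\le2\hat\rho$, \eqref{v0} gives $|z[Y_1^{t_1}]|\lesssim\rho^\beta\hat\rho^{\delta_*}=o(\Lambda)$. This proves (i). It also shows that $z_\infty$ does not depend on $K$, so it is defined on all of $\R$.

Finally integrate \eqref{z} for $\tilde\phi$ between $0$ and $\varrho$. The equation for $\tilde\phi$ contains the source $\ell^2S/Z_*$, and its nonlinear term is controlled by $D/Z_*$. We obtain, in $L^2(I)$,
$$\frac{\ell^{-i\omega}\mathsf a}{c_*Z_*}-\frac d{dt}\int_0^\varrho\av{\tilde\phi}r^{1+i\omega}dr=iz[\phi](\varrho)+O(\varrho^2)+o(1).$$
By \eqref{L2}, the integral on the left is $O(\varrho^2)$ in $L^2(I)$. Let $j\to\infty$ and then $\varrho\to0$, in the sense of distributions. This gives (ii).
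\end{proof}

\begin{lemma}\label{l:nonzero}
The function $z_\infty$ is not identically zero.
\end{lemma}

\begin{proof}
By \eqref{major}, $B(s_j+2/\kappa)\le B(s_j)/2$ for large $j$. Therefore
$$\int_0^2\frac{Z^2}{Z_*^2}\,d\sigma+\sup_{0\le\sigma\le2}\frac{\Lambda^2}{B(s_j)^2}\ge\frac34 .$$
By Lemma \ref{l:trace}(i), it suffices to show that the second term tends to zero.

Suppose instead that $\Lambda\gtrsim B(s_j)$ at some time $t$ with $0\le\sigma\le2$. Let $t_c$ be a corresponding maximizer in \eqref{rho}. Then $\rho_c:=\rho(t_c)=\rho_0(t_c)\ge\rho(t)$, and $\rho^2$ is affine with slope $\pm1$ between $t$ and $t_c$ in the original variables. By \eqref{small}, the rescaled distance between these two times tends to zero.

On bounded $\sigma$-intervals we have $\rho\lesssim\rho_c$, since $\Lambda\lesssim B(s_j)$. Also $Z_*\lesssim\sqrt\kappa\,\rho_c^{\beta+3\delta}$. Hence
\be\label{Mbig}
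M:=\rho_c^{\beta+2\delta}/Z_*\gtrsim\rho_c^{-\delta}/|\log\rho_c| .
\ee
Write $\hat\rho_c=\rho_c/\ell$. By the definition of $\rho_0$, we have $|z[\phi](\hat\rho_c,t_c)|=(1+o(1))M$. By Proposition \ref{p:outer}(ii) in $L^\infty$, we have $|\phi|\lesssim M$ for $r\ge\hat\rho$. For $r\le\hat\rho$ we have $|\phi|\lesssim M\rho_c^{-2\delta}$.

Now integrate \eqref{z} from $\hat\rho_c$ to $1$ at time $t_c$. The value at $r=1$ and the term $\mathsf E$ contribute $O(1)$. Since $|\mathsf N|\lesssim\ell^\delta r^{\delta-2}M$, the nonlinear term contributes $o(M)$.

It remains to estimate the contribution of $\phi_t$. Differentiating \eqref{eqphi} in time gives a linear parabolic equation for $\phi_t$, with potential $O(r^{-2})$ and source $O(1+r^{-2}|\phi||v^0_t|)$. Apply the local maximum estimate on an annular cylinder of size $r$. Using $\int_I\mathcal D_1\lesssim1$ and \eqref{v0}, we get
$$r^2|\phi_t|\lesssim1+\ell^\delta r^2\sup|\phi|,$$
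where the supremum is over that cylinder. Sum over the dyadic scales between $\hat\rho_c$ and $1$, and note that $\hat\rho_c^2\rho_c^{-2\delta}\to0$. We find $M\lesssim|\log\rho_c|+o(M)$, which contradicts \eqref{Mbig}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
Let
$$\Omega_0=\omega\Big(\frac1\beta-\frac1{2\kappa_\infty}\Big).$$
Since $\kappa_\infty>\beta/2$, and by the choice of $\epsilon$, we can fix $\eta_1$ with $\eta_0<\eta_1<\Omega_0$. Take a real function $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$. For large $\mathsf L$ put $\chi_{\mathsf L}(\sigma)=\chi(\sigma/\mathsf L)$ and $f=\chi_{\mathsf L}b\in H^{1/2}(\R)$. By \eqref{b}, $\|\chi_{\mathsf L}'b\|_2\lesssim\mathsf L^{-1/2}$.

Lemma \ref{l:trace}(iii), applied with the test function $\chi_{\mathsf L}e^\sigma$, together with Lemma \ref{l:trace}(ii), gives
\be\label{upper}
\int\im(\bar ff')\,d\sigma\le-\Omega_0\|f\|_2^2+C\mathsf L^{-1/2}\|f\|_2 .
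\ee

Let $\pi(\eta)$ be a smooth function supported in $(\eta_0,\infty)$ and equal to $1$ for $\eta\ge\eta_1$. Both $\pi$ and $\pi\mathsf m$ are Fourier multipliers of order zero. The commutator of either one with $\chi_{\mathsf L}$ is a pseudodifferential operator of order $-1$, whose symbol seminorms near $\sigma$ are $O(\mathsf L^{-1}(1+\sigma^2/\mathsf L^2)^{-1})$. By \eqref{b}, such a commutator maps $b$ and $\bar b$ to functions of $H^1$ norm $O(\mathsf L^{-1/2})$. So Proposition \ref{p:relation}(i) gives
$$|\hat f(\eta)|\le|\hat f(-\eta)|+|\hat h(\eta)|\quad\text{for }\eta\ge\eta_1,\qquad\text{with }\|h\|_{H^1}\lesssim\mathsf L^{-1/2}.$$
By Plancherel's theorem,
\be\label{lower}
\int\im(\bar ff')\,d\sigma=\frac1{2\pi}\int_0^\infty\eta\big(|\hat f(-\eta)|^2-|\hat f(\eta)|^2\big)d\eta\ge-\eta_1\|f\|_2^2-C\mathsf L^{-1/2}\|f\|_2-C\mathsf L^{-1}.
\ee

Since $\eta_1<\Omega_0$, inequalities \eqref{upper} and \eqref{lower} yield $\|\chi_{\mathsf L}b\|_2\lesssim\mathsf L^{-1/2}$. Letting $\mathsf L\to\infty$ we find $b=0$, and hence $z_\infty=0$. This contradicts Lemma \ref{l:nonzero}. Therefore the blow-up is of type I.
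\end{proof}

\begin{thebibliography}{99}

\bibitem{cdz} K.-S. Chou, S.-Z. Du, G.-F. Zheng, On partial regularity of the borderline solution of semilinear parabolic problems, Calc. Var. Partial Differential Equations 30 (2007).

\bibitem{collot} C. Collot, Nonradial type II blow up for the energy-supercritical semilinear heat equation, Anal. PDE 10 (2017).

\bibitem{cmr} C. Collot, F. Merle, P. Rapha\"el, Strongly anisotropic type II blow up at an isolated point, J. Amer. Math. Soc. 33 (2020).

\bibitem{crs} C. Collot, P. Rapha\"el, J. Szeftel, On the stability of type I blow up for the energy super critical heat equation, Mem. Amer. Math. Soc. 260 (2019).

\bibitem{dmw} M. del Pino, M. Musso, J. Wei, Geometry driven type II higher dimensional blow-up for the critical heat equation, J. Funct. Anal. 280 (2021).

\bibitem{dmwz} M. del Pino, M. Musso, J. Wei, Y. Zhou, Collapsing-tube type II blow-up for the energy-supercritical heat equation, arXiv:2607.16733.

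\bibitem{fm} A. Friedman, B. McLeod, Blow-up of positive solutions of semilinear heat equations, Indiana Univ. Math. J. 34 (1985).

\bibitem{gk} Y. Giga, R. V. Kohn, Characterizing blowup using similarity variables, Indiana Univ. Math. J. 36 (1987).

\bibitem{hv} M. A. Herrero, J. J. L. Vel\'azquez, Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques, C. R. Acad. Sci. Paris S\'er. I 319 (1994).

\bibitem{lun} A. Lunardi, Analytic Semigroups and Optimal Regularity in Parabolic Problems, Birkh\"auser, 1995.

\bibitem{mm1} H. Matano, F. Merle, On nonexistence of type II blowup for a supercritical nonlinear heat equation, Comm. Pure Appl. Math. 57 (2004).

\bibitem{mm2} H. Matano, F. Merle, Classification of type I and type II behaviors for a supercritical nonlinear heat equation, J. Funct. Anal. 256 (2009).

\bibitem{mtz} H. Miura, J. Takahashi, Y. Zhou, Type I blow-up and energy collapsing for the energy-critical nonlinear heat equation in higher dimensions, arXiv:2612.41244.

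\bibitem{miz} N. Mizoguchi, Nonexistence of type II blowup solution for a semilinear heat equation, J. Differential Equations 250 (2011).

\bibitem{pqs} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I, Duke Math. J. 139 (2007).

\bibitem{q1} P. Quittner, Optimal Liouville theorems for superlinear parabolic problems, Duke Math. J. 170 (2021).

\bibitem{q2} P. Quittner, Uniqueness of singular self-similar solutions of a semilinear parabolic equation, Differential Integral Equations 31 (2018).

\bibitem{simon} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. 118 (1983).

\bibitem{ww} K. Wang, J. Wei, Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation, arXiv:2101.07186.

\bibitem{www} K. Wang, J. Wei, K. Wu, A Liouville theorem for supercritical Fujita equation and its applications, arXiv:2501.03574.

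\bibitem{wat} G. N. Watson, A Treatise on the Theory of Bessel Functions, 2nd ed., Cambridge University Press, 1944.

\end{thebibliography}

\end{document}
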